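# Automatic groups have unsolvable isomorphism problem and need not be biautomatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether two synchronously automatic groups are isomorphic. We also give an explicit automatic group, with 12 generators and 20 commutator relations, that has no biautomatic subgroup of finite index. Both results follow from a new combination theorem for amalgams over free subgroups of a product of two free groups.

## 1. Introduction

An *automatic structure* on a group $G$ is a regular language over a finite generating alphabet that maps onto $G$, such that words whose values differ by right multiplication by at most one generator synchronously fellow travel. Letters may represent the identity. The structure is *biautomatic* if the corresponding property also holds for left multiplication.

Two problems go back to the book of Epstein et al. [ECH] and are recorded as open in Rees's survey [R, §§2.1–2.2]. Is the isomorphism problem unsolvable for automatic groups, as conjectured in [ECH]? Is every automatic group biautomatic?

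**Previous results.** The isomorphism problem is solvable for hyperbolic groups (Sela [S], Dahmani–Guirardel [DG]) and for their central extensions (Bridson–Reeves [BR]). It was known to be unsolvable in four classes that contain the automatic groups:

- asynchronously automatic groups (Miller [Mil], with [BGSS]);
- combable groups (Bridson [B1]);
- Cayley automatic groups (Miasnikov–Šunić [MS]);
- groups with at most quadratic Dehn function (Olshanskii–Sapir [OS]).

On the second problem, combable groups need not be bicombable [B2], Cayley automatic groups need not be Cayley biautomatic [MS], and CAT(0) groups need not be biautomatic (Leary–Minasyan [LM]).

**New results.** We settle both problems.

**Theorem A.** *There is no algorithm which, given finite presentations and automatic structures for two torsion-free automatic groups, decides whether the groups are isomorphic.*

**Theorem B.** *Let $V=F(x,y)\times F(x,y)$, and put*
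$$H_1=\langle (x,x),(y,y)\rangle,\qquad H_2=\langle (x,x^2),(y,y^2)\rangle,$$
$$H_3=\langle (x^4,x),(y,y^4)\rangle,\qquad H_4=\langle (x^2,x),(y^2,y)\rangle .$$
*The group $\langle V,s_i,t_i\mid [s_i,H_i]=[t_i,H_i]=1,\ 1\le i\le4\rangle$ is automatic, and none of its finite-index subgroups is biautomatic.*

We do not settle the conjugacy problem for automatic groups or the isomorphism problem for biautomatic groups.

**Method.** Bogopolski and Ventura [BV], following [BMV], let $F_2\times F_2$ act on $F_3=F_2*\langle q\rangle$ by the automorphisms $q\mapsto uqv$. This turns the undecidability of Mihailova's subgroups of $F_2\times F_2$ into an undecidable orbit problem. We use the same automorphisms to produce isomorphisms between amalgams, and we arrange that every isomorphism yields one of them.

Mihailova's subgroups meet both factors and are not finitely presented. To obtain automatic groups, we replace them by free subgroups that meet neither factor.

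Right-to-left normal forms in amalgams are classical [BGSS, HHRS], but in general they fellow travel only asynchronously. The new ingredients are a retraction that contracts whenever it changes a length (§2), and a finite-state clock that turns this contraction into synchronous fellow travelling (§3).

## 2. Tracks

Let $A,B$ be free groups with fixed finite bases and Cayley trees $T_A,T_B$. Put $V=A\times B$ and $Z=T_A\times T_B$, so that $V$ is the vertex set of $Z$.

A *weight* $w$ assigns a positive rational length to each basis letter of $A$ and of $B$. It gives metrics on the two trees, and their sum is a $V$-invariant metric $d_w$ on $Z$. All these metrics are bi-Lipschitz equivalent. We write $|v|_w=d_w(1,v)$.

Let $X$ be a finite connected based graph. Label each oriented edge $e$ by a pair $(\alpha(e),\beta(e))\in A\times B$ of nontrivial reduced words, with inverse labels on inverse edges. We call $X$:

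- *folded* if, at each vertex, the first labels of the outgoing oriented edges begin with distinct letters, and so do the second labels;
- *balanced* if there is an integer weight $\nu$ with $|\alpha(e)|_\nu=|\beta(e)|_\nu$ for every $e$.

Suppose both conditions hold. Map the universal cover of $X$ into $Z$, sending the base point to $1$ and traversing the two labels of each edge at equal $\nu$-speed. The image $T$ is a **track**. By foldedness, the coordinate projections embed $T$ as subtrees $T^A\subset T_A$ and $T^B\subset T_B$.

The labels of based loops form the *group of the track*, $H\le V$. It is isomorphic to $\pi_1X$, acts freely and cocompactly on $T$, and projects injectively to both factors.

A *break point* of $T$ is a point at least one of whose coordinates is a vertex. Break points cut $T$ into *arcs*, each a straight segment in a square of $Z$. For a weight $w$, let $w^A,w^B$ be the metrics on $T$ pulled back from the two trees. Thus $d_w=w^A+w^B$ on $T$, and $\nu^A=\nu^B$.

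**Definition.** A finite family of tracks $T_i$ is *separated* if there are weights $\mu_i$ such that, whenever $i\ne j$, every arc of $T_j$ is strictly shorter for $\mu_i$ than for $\mu_j$.

**Theorem C.** *Let $H_i$ be the groups of a separated family of tracks, and let $C_i$ be automatic groups. Then*
$$G=\langle V,\ C_i\mid [H_i,C_i]=1\ \text{ for all } i\rangle$$
*is automatic.*

The group $G$ is the fundamental group of a star of groups, with centre $V$, leaves $W_i=H_i\times C_i$, and edge groups $H_i$. We will use its Bass–Serre tree.

### The retraction

Fix one track $T$ with its weights $\mu,\nu$. For $z=(a,b)\in Z$, let $\pi_A(z)\in T$ be the point whose first coordinate is the point of $T^A$ nearest to $a$. Define $\pi_B(z)\in T$ similarly, using $b$.

Let $\rho(z)$ be the unique point of the segment $[\pi_A,\pi_B]\subset T$ with
$$\mu^A(\pi_A,\rho)=\mu^B(\rho,\pi_B),\qquad\text{equivalently}\qquad d_\mu(\pi_A,\rho)=\mu^B(\pi_A,\pi_B).\tag{1}$$
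Then $\rho:Z\to T$ is an $H$-equivariant retraction. Put
$$\lambda(z)=d_\nu(\rho(z),z)=d_\nu(a,T^A)+d_\nu(b,T^B)+\nu^A(\pi_A,\pi_B).\tag{2}$$
Subscripts will indicate which track is meant. Distances along $T_i$ and its translates are measured with $d_{\mu_i}$.

**Lemma 2.1.** *The map $\rho_i$ is $1$-Lipschitz for $d_{\mu_i}$, and hence $\lambda_i$ is Lipschitz. There is $\kappa<1$ such that, for all $i,j$ and every arc $I$ of a translate $vT_j$, one of the following holds:*

1. *$\rho_i|_I$ is $\kappa$-Lipschitz;*
2. *$\rho_i|_I$ is an isometric embedding and $\lambda_i|_I$ is constant.*

*Proof.* Drop the subscript $i$. On a closed square of $Z$, each of $\pi_A,\pi_B$ takes values in a single edge of the universal cover of $X$. So both take values in one geodesic segment $J\subset T$. Orient $J$, and let $f^A,f^B$ be increasing arclength coordinates on $J$ for $\mu^A,\mu^B$. By (1),
$$(f^A+f^B)(\rho)=f^A(\pi_A)+f^B(\pi_B).\tag{3}$$
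The left side is the $d_\mu$-arclength coordinate of $\rho$. On the square, each term on the right is an affine function of one coordinate, with slope $0$ or $\pm1$ in $\mu$-arclength. Thus $\rho$ is $1$-Lipschitz on each square, and hence on $Z$.

There are finitely many arcs up to translation. For $j\neq i$, separation therefore gives (1) with a uniform $\kappa<1$.

Let $j=i$, and let $l_A,l_B>0$ be the $\mu$-lengths of the projections of $I$. By (3), $\rho$ maps $I$ at constant speed onto a segment of length $|\varepsilon_Al_A+\varepsilon_Bl_B|$, where $\varepsilon_A,\varepsilon_B\in\{0,\pm1\}$. Unless $\varepsilon_A=\varepsilon_B\ne0$, it multiplies lengths by at most $\max(l_A,l_B)/(l_A+l_B)<1$.

If $\varepsilon_A=\varepsilon_B\ne0$, then $I\subset T^A\times T^B$. The points $\pi_A,\pi_B$ move along $J$ in the same direction, and at the same $\nu$-speed because the track is balanced. So $\rho$ is isometric on $I$, and $\lambda$ is constant there by (2). ∎

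### Grids

The break points of all the translates $vT_j$ form finitely many $V$-orbits and have rational coordinates. So there is an integer $N$ with the following property. The set $P_i$ of points of $T_i$ at $\nu_i^A$-distance in $\frac1N\mathbb Z$ from $1$ contains $\pi_A(z)$ and $\pi_B(z)$ for every such break point $z$.

The set $P_i$ cuts $T_i$ into segments whose $\mu_i^A$- and $\mu_i^B$-lengths take finitely many rational values. Multiply all the $\mu_i$ by a common integer so that these lengths become integers. This changes neither $\rho_i$ nor $\kappa$.

The *grid* of $T_i$ consists of the points at integer distance from $1$. It is $H_i$-invariant, contains $P_i$, and cuts $T_i$ into unit *grid edges*. By (1), $\rho_i$ sends each break point of each $vT_j$ to a grid point. By Lemma 2.1, each grid edge of $vT_j$ is therefore of one of two kinds:

- **short:** $\rho_i$ is $\kappa$-Lipschitz on it;
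- **rigid:** $\rho_i$ maps it isometrically onto a grid edge, and $\lambda_i$ is constant on it.

Let $R_i(z)$ be the grid point nearest to $\rho_i(z)$, with ties broken by an $H_i$-invariant orientation of the grid edges. Then $R_i$ is $H_i$-equivariant. Fix an integer $r$ with $\kappa r+\frac12\le r$.

**Lemma 2.2.** *Let $z,z'$ be grid points of $vT_j$ at distance $m$. Then $d(R_iz,R_iz')\le m$. If $m\le r$, then also $d(R_iz,\rho_iz')\le r$.*

*Proof.* For the first claim we may take $m=1$. It is clear for a rigid edge. For a short edge, the distance is an integer at most $\kappa+1<2$.

For the second claim, let $z=z_0,\dots,z_m=z'$ be the grid path. If all its edges are short, the distance is at most $\frac12+\kappa r\le r$. Otherwise $\rho_iz_l=R_iz_l$ for some $l$, and the distance is at most $l+(m-l)\le r$. ∎

## 3. Proof of Theorem C

### Words for $V$

Let $\#$ be a letter representing the identity. For $v=(a,b)$, define a word $w_i(v)$ by shuffling the reduced words $a$ and $b$ as follows. While both have unwritten letters, write the next letter of the one whose written part has smaller $\mu_i$-length, choosing $a$ in a tie. Then write what remains. Finally, insert $\nu_i(s)-1$ copies of $\#$ after each letter $s$. The resulting word has length $|v|_{\nu_i}$.

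**Lemma 3.1.**

(a) *The language $w_i(V)$ is regular. Two paths labelled by its words, with boundedly close initial points and boundedly close terminal points, synchronously fellow travel at bounded distance.*

(b) *Fix $z\in Z$ and $M>0$. On the set of $v$ with $d_{\mu_i}(1,\rho_i(vz))\le M$, the function*
$$v\longmapsto\big(\rho_i(vz),\ \lambda_i(vz)-|v|_{\nu_i}\big)$$
*takes finitely many values, and each fibre has regular image under $w_i$.*

*Proof.* Drop the subscript $i$.

(a) Until one word is exhausted, the difference of the written $\mu$-lengths is bounded. So a finite automaton can check the shuffling rule.

The path is at bounded Hausdorff distance from the curve that moves each coordinate at unit $\mu$-speed until that coordinate arrives. In a product of trees, such curves with nearby endpoints are uniformly close. Up to bounded error, the path is also a unit-speed $d_\nu$-geodesic. Geodesics with nearby initial points and bounded Hausdorff distance synchronously fellow travel.

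(b) Evaluate $\pi_A,\pi_B,\rho$ at $vz$. Let $m$ be the median of $1,\pi_A,\pi_B$ in $T$, and put
$$\delta=\mu^A(1,\pi_A)-\mu^B(1,\pi_B).$$
If $d_\mu(1,\rho)\le M$, then $d_\mu(1,m)\le M$, and $|\delta|\le M$ by (1). Since $z$ is fixed, this leaves finitely many possibilities for $(m,\delta)$.

The pair $(m,\delta)$ gives the position of $\rho$. It lies at signed distance $\delta-\mu^A(1,m)+\mu^B(1,m)$ from $m$, towards $\pi_A$ if this number is positive and towards $\pi_B$ otherwise. The relevant initial parts of these two directions are determined by bounded prefixes of $a$ and $b$.

We now describe the automaton. The geodesics from $1$ to the two coordinates of $vz$ are spelled by $a$ and $b$, apart from bounded terminal parts, which a bounded buffer handles. The points $\pi_A,\pi_B$ are where these geodesics leave $T^A,T^B$, or end. By foldedness, the automaton detects these places by following each word in $X$.

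From bounded prefixes, it finds $m$ or detects that $d_\mu(1,m)>M$. It also records the difference between the $\mu$-lengths read so far inside $T^A$ and inside $T^B$. By the shuffling rule, this difference is bounded until one of these two portions ends, and it is monotone afterwards. A bounded counter therefore computes $\delta$ or detects that $|\delta|>M$. This determines $\rho$.

Finally, $d_\nu(\rho,vz)-d_\nu(1,v)$ is determined by $\rho$, $z$, and bounded prefixes and suffixes of $a$ and $b$, with short words stored in full. ∎

### Normal expressions

Every $g\in G$ has a *reduced expression*
$$g=v_0c_1v_1\cdots c_nv_n,\qquad v_k\in V,\quad 1\ne c_k\in C_{i_k},$$
in which $v_k\notin H_{i_k}$ whenever $0<k<n$ and $i_k=i_{k+1}$. By the normal form theorem for amalgams, it is unique up to moving elements of $H_{i_k}$ across $c_k$.

Define grid points $p_k\in T_{i_k}$ from right to left:
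$$p_{n+1}=1,\qquad p_k=R_{i_k}(v_kp_{k+1})\quad(1\le k\le n).\tag{4}$$
Choose a finite set $Q_i\ni1$ of representatives for the $H_i$-orbits of grid points. By equivariance and freeness, each $g$ has exactly one reduced expression with $p_k\in Q_{i_k}$ for all $k$. Call this expression *normal*.

If $i_k=i_{k+1}$ and (4) holds with $p_k,p_{k+1}\in Q_{i_k}$, then the condition $v_k\notin H_{i_k}$ is equivalent to $v_k\ne1$.

### The clock

Let $P$ be an integer, to be chosen below. Given a reduced expression, define $D_k:T_{i_k}\to\mathbb R$ from left to right. At grid points put
$$\begin{aligned}D_1(p)&=\big\lceil d_{\nu_1}(1,v_0p)\big\rceil+P,\\ D_{k+1}(p)&=\big\lceil D_k(\rho_{i_k}(v_kp))+\lambda_{i_k}(v_kp)\big\rceil+P,\end{aligned}\tag{5}$$
and extend linearly over grid edges.

Let $\Lambda$ bound the variation of $d_{\nu_1}(1,\cdot)$, and of every $\lambda_i$, on every grid edge of every translate of a track. Fix an integer $S\ge\Lambda/(1-\kappa)$.

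**Lemma 3.2.** *Every $D_k$ is $S$-Lipschitz.*

*Proof.* This is clear for $D_1$. Assume it for $D_k$, and consider the quantity inside the ceiling that defines $D_{k+1}$. Across a rigid edge it changes by at most $S$. Across a short edge it changes by at most $\kappa S+\Lambda\le S$. Since $S$ is an integer, taking ceilings preserves the bound. ∎

For a normal expression with $n\ge1$, put
$$e_0=D_1(p_1)-|v_0|_{\nu_1},\qquad e_k=D_{k+1}(p_{k+1})-D_k(p_k)-|v_k|_{\nu_{i_k}}\quad(0<k<n).$$
The point $\rho_{i_k}(v_kp_{k+1})$ is within $\frac12$ of $p_k$, and the sets $Q_i$ are finite. By Lemma 3.2, $|e_k-P|$ is bounded independently of $g$, $k$ and $P$. Fix $P$ so large that every $e_k$ is nonnegative.

Choose for each $C_i$ an automatic structure with unique representatives $[c]$. Represent $g$ by the word
$$w(g)=w_1(v_0)\,\#^{e_0}\,[c_1]\,w_{i_1}(v_1)\,\#^{e_1}\,[c_2]\cdots[c_n]\,w_{i_n}(v_n).$$
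In this word, the subword $[c_k]$ begins at time
$$D_k(p_k)+\sum_{l<k}\operatorname{length}[c_l].\tag{6}$$

### Regularity

Define the $k$th *state* of a normal expression to be $(i_k,p_k,J_k)$, where $J_k$ is the restriction of $D_k-D_k(p_k)$ to the closed $r$-ball about $p_k$. This function is $S$-Lipschitz, integral at grid points, and linear on grid edges. So only finitely many states occur.

Let $z$ be a grid point within $r$ of $p_{k+1}$. By Lemma 2.2, $\rho_{i_k}(v_kz)$ lies in the $r$-ball about $p_k$. By (5), both $J_{k+1}$ and $e_k$ are therefore determined by the $k$th state, the pair $(i_{k+1},p_{k+1})$, and the values
$$\big(\rho_{i_k}(v_kz),\ \lambda_{i_k}(v_kz)-|v_k|_{\nu_{i_k}}\big)$$
at these finitely many points $z$. Here we use that $D_k(p_k)$ and $|v_k|_{\nu_{i_k}}$ are integers. The same data decide whether (4) holds.

By Lemma 3.1(b), the blocks $[c_k]\,w_{i_k}(v_k)\,\#^{e_k}$ that lead from one given state to another form a regular language. The same holds for the final blocks that may follow a given state. It also holds for the initial blocks that lead to a given state, because $d_{\nu_1}(1,v_0z)-|v_0|_{\nu_1}$ depends only on $z$ and on bounded suffixes of the coordinates of $v_0$.

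Thus $w(G)$ is obtained by substituting regular languages for the edges of a finite automaton. Hence it is regular.

### Fellow travelling

First let $s$ be a generator of $V$. Replace $v_n$ by $v_ns$ in the normal expression of $g$. This gives a reduced expression of $gs$ with the same functions $D_k$ and new points $p_k'$.

By Lemma 2.1, $d(p_n,p'_n)\le K$ for a uniform constant $K$. By Lemma 2.2 and downward induction, $d(p_k,p_k')\le K$ for every $k$.

Write $p_k'\in h_kQ_{i_k}$ with $h_k\in H_{i_k}$, and put $h_0=1$ and $h_{n+1}=s$. The elements $h_k$ have uniformly bounded length. The normal expression of $gs$ has the same $c_k$, has $V$-syllables $h_k^{-1}v_kh_{k+1}$, and has clock functions $p\mapsto D_k(h_kp)$.

By (6), the times at which $[c_k]$ begins in $w(g)$ and in $w(gs)$ differ by
$$|D_k(p_k)-D_k(p'_k)|\le SK.$$
Along $[c_k]$, corresponding vertices differ by $h_k$, which commutes with $C_{i_k}$. Corresponding $V$-subpaths fellow travel by Lemma 3.1(a), and the paddings $e_k$ are bounded. So $w(g)$ and $w(gs)$ synchronously fellow travel.

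Now let $s\ne1$ be a generator of $C_i$. There are two cases.

- Suppose $n\ge1$, $i_n=i$ and $v_n\in H_i$. Normality gives $v_n=1$. If $c_ns\neq1$, only the final subword $[c_n]$ changes, to $[c_ns]$, and these fellow travel. If $c_ns=1$, apply the next case to $gs$ and $s^{-1}$.
- Otherwise, the normal expression of $gs$ is that of $g$ followed by $s\cdot1$. So $w(gs)$ is $w(g)$ followed by a word of bounded length.

This proves Theorem C. ∎

## 4. Proof of Theorem B

### Automaticity

Each $H_i$ is the group of a track whose graph is a two-petal rose. A petal labelled $(x^a,x^b)$ is balanced by giving the two copies of $x$ the weights $b$ and $a$. The same applies to $y$. The exponent vectors are:

| petal | $H_1$ | $H_2$ | $H_3$ | $H_4$ |
|---|---|---|---|---|
| $x$ | $(1,1)$ | $(1,2)$ | $(4,1)$ | $(2,1)$ |
| $y$ | $(1,1)$ | $(1,2)$ | $(1,4)$ | $(2,1)$ |

In each row the four directions are distinct. Let the values of $\mu_i$ on the two copies of a letter form the Euclidean unit vector in the corresponding direction. The strict Cauchy–Schwarz inequality gives the separation inequalities, and they survive rational approximation. Theorem C, with $C_i=F(s_i,t_i)$, shows that the group $G$ is automatic.

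Suppose now that a finite-index subgroup $G_0$ is biautomatic. We will produce an impossible family of curves in a square. The obstruction is related to the failure of pseudo-segments to extend to pseudo-lines [Ch].

### Step 1: paths in $G$

By a *path system* on a graph we mean a choice of edge paths $\sigma(p,q)$ between all pairs of vertices, with pauses allowed, such that for some $K$:

- **(P1)** $\sigma(p,q)$ and $\sigma(p',q')$ are at Hausdorff distance at most $K(1+d(p,p')+d(q,q'))$;
- **(P2)** a subpath of $\sigma(p,q)$ running from $p'$ to $q'$ is at Hausdorff distance at most $K$ from $\sigma(p',q')$.

A biautomatic structure with uniqueness gives a path system on $G_0$. Indeed, (P1) follows from fellow travelling. For (P2), every subword of an accepted word becomes an accepted word after adding a prefix and a suffix of bounded length. Moving endpoints a bounded distance then gives a path system on the standard Cayley graph of $G$.

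The cosets of $A$, $B$ and the $H_i$ are uniformly quasiconvex for this system: a path with both ends in such a coset stays boundedly close to it. To see this, let $J$ be $A$, $B$ or $H_i$, and let $J'$ be $B$, $A$ or $C_i$ respectively.

Every finite-index subgroup of $J'$ fixes exactly one vertex of the Bass–Serre tree. Its centralizer lies in that vertex group, and therefore equals $J$. Consequently $G_0\cap gJg^{-1}$ is the centralizer in $G_0$ of the finitely generated group $G_0\cap gJ'g^{-1}$. Centralizers of finite sets are quasiconvex for any biautomatic structure (Gersten–Short [GS]). The cosets $gJ$ fall into finitely many $G_0$-orbits, so the constants are uniform.

### Step 2: paths in a square

A path that leaves $V$ at $v$ along a $C_i$-edge can first return to $V$ only in $vH_i$. By (P2) and quasiconvexity, the paths $\sigma(p,q)$ with $p,q\in V$ stay boundedly close to $V$. Applying the retraction $G\to V$ that kills all the $C_i$ gives a path system on $V$, for which the same cosets are uniformly quasiconvex.

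If the first coordinate of such a path leaves the segment $[p_A,q_A]\subset T_A$, it returns through the same vertex. That excursion has both ends in one coset of $B$, so it stays near this coset. The second coordinate behaves in the same way. Thus $\sigma(p,q)$ stays boundedly close to the box $[p_A,q_A]\times[p_B,q_B]$.

For $N=2^n$ with $n\geq 1$, put $u_k=x^{2^k}y^{2^k}$ and $u_k'=x^{2^k}y^{2^{k+1}}$. The word
$$x^2\,u_0u_1\cdots u_n\,u'_{n+1}u'_n\cdots u'_0\,x^3$$
has length $16N$. In it, $u_k$ occupies the interval $[2^{k+1},2^{k+2}]$, and $u'_k$ occupies $[16N-6\cdot2^k,\,16N-3\cdot2^k]$.

Pairs of prefixes of this word form a square $[0,16N]^2\subset Z$. Nearest-point projection gives a path system on this square, with constants independent of $N$. Reading off labels shows that the $i$th curve below lies in a translate of $T_i$:

1. the diagonal;
2. the segment from $(2,4)$ to $(4N,8N)$;
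3. the broken line through $(3N,6N)$, $(4N,10N)$, $(6N,10.5N)$;
4. the segment from $(4N,10N)$ to $(16N-6,16N-3)$.

The system's path between the ends of one of these curves stays near both the coset and the box. Since the projections of a track are bi-Lipschitz embeddings, the path stays near the curve itself.

### Step 3: the scaling limit

Rescale by $1/N$ and take Hausdorff limits along a nonprincipal ultrafilter. For points $p\le q$ of $[0,16]^2$, ordered coordinatewise, we obtain a compact connected set $\sigma(p,q)$. It contains $p$ and $q$ and lies in their box. By (P1) it depends continuously on $(p,q)$. By (P2),
$$\sigma(p,q)=\sigma(p,z)\cup\sigma(z,q)\qquad\text{for every }z\in\sigma(p,q).\tag{7}$$

By (7) and the box property, any two points of $\sigma(p,q)$ are comparable. So $\sigma(p,q)$ is a monotone arc. It meets each *level* $\{(a,b):a+b=\tau\}$ between its endpoints exactly once. On a given level, "above" will mean having larger second coordinate.

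By Step 2, the family contains these four arcs:
$$(0,0)\to(16,16),\qquad (0,0)\to(4,8),$$
$$(3,6)\to(4,10)\to(6,10.5),\qquad (4,10)\to(16,16).$$

**Lemma 4.1.** *Suppose that $m\in\sigma(p,m^+)$, that $q\ge m$, and that $\sigma(m,q)$ passes strictly above $m^+$. Then $\sigma(p,q)$ passes strictly above $m^+$ and is nowhere below $\sigma(p,m^+)$.*

*Proof.* Move a point $z$ along $\sigma(m,q)$, from the level of $m^+$ to $q$. Initially $\sigma(p,z)$ is strictly above $m^+$ on that level.

Suppose some $\sigma(p,z)$ contained $m^+$. By (7) it would contain $\sigma(p,m^+)$, hence $m$, and hence $\sigma(m,z)$. But $\sigma(m,z)\subset\sigma(m,q)$ contains a different point on the level of $m^+$, which is impossible. By continuity, $\sigma(p,q)$ passes strictly above $m^+$.

If $\sigma(p,q)$ were below $\sigma(p,m^+)$ on some level, the two arcs would meet on a later level. By (7) they would agree up to that meeting point, a contradiction. ∎

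Let $q=(16,16)$. Apply the lemma with $p=(3,6)$, $m=(4,10)$ and $m^+=(6,10.5)$. Its hypothesis holds because $\frac12>\frac14$. So $\sigma((3,6),q)$ is nowhere below the segment of slope $4$ from $(3,6)$ to $(4,10)$. In particular, it passes strictly above $(4,8)$.

Apply the lemma again, with $p=(0,0)$, $m=(3,6)$ and $m^+=(4,8)$. It shows that $\sigma((0,0),q)$ passes above $(4,8)$. But this arc is the diagonal. This contradiction proves Theorem B. ∎

## 5. Proof of Theorem A

### 5.1 Reversible machines

A *counter machine* has finitely many states and finitely many instructions $s\to s'$. Each instruction tests $c=0$, tests $c>0$, increments a counter ($c^+$), decrements a positive counter ($c^-$), or does nothing.

The machine is *deterministic* if any two instructions leaving the same state are the two tests of one counter. It is *reversible* if the same holds for instructions entering a state. Its *inverse* is obtained by reversing all arrows and exchanging $c^+$ with $c^-$.

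The next lemma is standard (Bennett [Be], Morita [Mo]). We include a proof of the form we need.

**Lemma 5.1.** *There is a computable family of deterministic reversible machines with the following properties. Each has a state $s_0$ that no instruction enters and a state $s_1$ that no instruction leaves. Started at $s_0$ with zero counters, it either reaches $s_1$ with zero counters ("accepts") or never reaches $s_1$. Acceptance is undecidable.*

*Proof.* It is undecidable whether a deterministic counter machine, started with zero counters, reaches its final state [Min]. Using idle instructions, arrange that nothing enters the initial state, nothing leaves the final state, and at most two instructions enter any state.

Add two counters $h,t$, and consider the following program. Here $\varepsilon\in\{0,1\}$, and a list of labels denotes a chain of instructions.
$$\mathrm{in}\xrightarrow{t=0}L_0,\qquad L_0\xrightarrow{h>0,\,h^-}L_1,\qquad L_1\xrightarrow{h>0,\,h^-,\,t^+,\,t>0}L_0,$$
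$$L_\varepsilon\xrightarrow{h=0}K_\varepsilon,\qquad K_\varepsilon\xrightarrow{t>0,\,t^-,\,h^+,\,h>0}K_\varepsilon,\qquad K_\varepsilon\xrightarrow{t=0}\mathrm{out}_\varepsilon .$$
This program is deterministic and reversible. It takes $(h,t)=(2m+\varepsilon,0)$ to $(m,0)$ at $\mathrm{out}_\varepsilon$. Its inverse therefore merges two entrances reversibly.

Insert a copy of the inverse before every state entered by two instructions. The machine is now reversible, and it reaches its final state exactly when it did before. Finally, attach the inverse of the whole machine at the final state, and let $s_1$ be the new copy of the initial state $s_0$. ∎

### 5.2 A folded graph that simulates the machine

We encode counters arithmetically, as in [Min], and store the current configuration in the discrepancy between the two labels of a path. Related encodings appear in recent work of Carvalho [Ca] and Kazachkov [K].

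Fix a machine from Lemma 5.1. Assign distinct primes to its counters, and let $\ell$ be their product. Encode counter values $(c_p)$ by the integer $(\ell+1)\prod p^{c_p}$.

An instruction $I$ then acts as multiplication by $p$, $1/p$ or $1$. It gives a bijection $\operatorname{dom}I\to\operatorname{im}I$ between sets of positive integers that are unions of residue classes modulo $\ell$. Give $s_0$ the multiplier $\ell+1$, give $s_1$ the multiplier $1/(\ell+1)$, and give all other states the multiplier $1$.

Let $F_0=F(x,y)$. We build a graph $X_0$ with labels in $F_0\times F_0$.

- For each state or instruction $j$, with multiplier $b/a$ in lowest terms, take a vertex $m_j$ with a loop labelled $(x^a,x^b)$.
- For each $j$, take two directed cycles with vertices $\mathrm{in}_j[k]$ and $\mathrm{out}_j[k]$, $k\in\mathbb Z/\ell$. Label their edges $k\to k+1$ by $(x,x)$.
- Add edges $\mathrm{in}_j[0]\to m_j\to\mathrm{out}_j[0]$ labelled $(y,y)$.
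- For each instruction $I:s\to s'$, add $(y,y)$-edges $\mathrm{out}_s[k]\to\mathrm{in}_I[-k]$ for the residues $k$ of $\operatorname{dom}I$, and $\mathrm{out}_I[k]\to\mathrm{in}_{s'}[-k]$ for the residues $k$ of $\operatorname{im}I$.
- Delete the in-cycle of $s_0$ together with its $y$-edge, and put $o=m_{s_0}$. Replace the out-cycle of $s_1$ by a single vertex $o'$, with no loop.

By determinism and reversibility, each vertex has at most one outgoing and at most one incoming $y$-edge. So the graph is folded.

Keep only the component of $o$. If it does not contain $o'$, then the machine does not accept, by the simulation below. We discard these effectively recognizable instances. Put $g=xy$.

**Lemma 5.2.** *The machine accepts if and only if some path from $o$ to $o'$ has a label $(u,v)$ with $ug=gv$.*

*Proof.* A *pass* from a vertex with value $n\ge1$ is the path from that vertex with first label $x^ny$, if there is one. It is unique, and its second label is $x^{n'}y$ for some new value $n'\geq 1$.

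By construction, successive passes from $o$ with value $1$ simulate the machine. They reach $o'$ exactly when the machine accepts, and the value is then $1$. Their concatenation satisfies $ug=gv$.

For the converse, consider a nonempty reduced path that does not begin with a reversed $y$-edge, and whose label satisfies $u\,xy=x^ny\,v$ for some $n\geq1$. By foldedness, $v$ is nonempty and $x^nyv$ is reduced as written. Multiplying this word on the right by $y^{-1}x^{-1}$ cancels at most a final $y$ or $xy$. It therefore cannot cancel the displayed $y$.

So $u$ begins with $x^ny$, and the path begins with a pass. The rest of the path satisfies the same equation with $n'$ in place of $n$. Since the path is reduced, the rest does not begin with a reversed $y$-edge. By induction, the whole path is a sequence of successive passes.

No $y$-edge enters $o$. So this argument applies, with $n=1$, to any reduced path from $o$ to $o'$ satisfying $ug=gv$. ∎

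Let $M_0\le F_0\times F_0$ be the group of labels of loops at $o$, and let $K$ be its first projection. The group $M_0$ is nonabelian and free, and both projections are injective on it.

The subgroup $K$ is its own normalizer in $F_0$. Indeed, its Stallings core has exactly one $x$-cycle of length $\ell+1$, and exactly one vertex of that cycle meets a $y$-edge. So the core has no nontrivial label-preserving automorphism.

### 5.3 An orbit problem for the automorphisms $q\mapsto uqv$

Let $F=F_0*\langle q\rangle$. Define two graphs with labels in $F\times F$:

- $X$ is $X_0$ with a loop $e$ at $o$ labelled $(q,qg)$;
- $X'$ is $X_0$ with an edge $e$ from $o$ to $o'$ labelled $(qg^{-1},q)$.

Both are folded, because no $y$-edge enters $o$ and no $x$-edge meets $o'$. Let $M,M'\le F\times F$ be their groups of loop labels at $o$.

**Lemma 5.3.** *Suppose that $\gamma\in\operatorname{Aut}(F)$ fixes $F_0$ pointwise, and that $(\gamma\times\gamma)(M)$ is conjugate to $M'$ in $F\times F$. Then the machine accepts.*

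*Proof.* Let $k$ be the label of a path from $o$ to $o'$ in $X_0$. Put $z=(1,g)$ and $z'=(g^{-1},1)k^{-1}$. Then
$$M=M_0*\langle(q,q)z\rangle,\qquad M'=M_0*\langle m'\rangle,\quad\text{where } m'=(q,q)z'.$$
Let $\Delta$ be the diagonal of $F_0\times F_0$. The labels of paths from $o$ to $o'$ in $X_0$ form the coset $M_0k$. So the condition in Lemma 5.2 is equivalent to
$$z'\in\Delta\,z\,M_0.\tag{8}$$

Since $\{x,y,\gamma(q)\}$ is a basis of $F$, we have $\gamma(q)=uq^{\varepsilon}v$ with $u,v\in F_0$ and $\varepsilon=\pm1$. Put $m=(u,u)(q,q)^\varepsilon(v,v)z$. By hypothesis,
$$(c,d)\,\langle M_0,m\rangle\,(c,d)^{-1}=M'$$
for some $(c,d)\in F\times F$. We may multiply $(c,d)$ on the left by any element of $M'$. We use this freedom to reduce to $(c,d)=1$.

Let $q'$ be the first coordinate of $m'$. Then $F=F_0*\langle q'\rangle$, and the first projection of $M'$ is $K*\langle q'\rangle$. For $1\ne h\in K$, cyclic reduction shows that $chc^{-1}$ is conjugate, within $K*\langle q'\rangle$, to an element of $K$. Since $F_0$ is malnormal in $F$, we may assume that $c\in F_0$.

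In both $\langle M_0,m\rangle$ and $M'$, the elements with first coordinate in $F_0$ are exactly those of $M_0$. Hence $(c,d)$ normalizes $M_0$. It follows that $c\in K$, and we may assume that $c=1$. Since the first projection is injective on $M_0$, the element $d$ now centralizes the second projection of $M_0$. That subgroup is nonabelian, so $d=1$.

Thus $m\in M'$. Its first coordinate contains just one letter $q^{\pm1}$, so $m=n\,m'^{\,\varepsilon}n'$ with $n,n'\in M_0$. Compare free product normal forms in each coordinate.

- If $\varepsilon=1$, then $(v,v)z=z'n'$.
- If $\varepsilon=-1$, then $(u,u)=nz'^{-1}$ and $(v,v)z=n'$, so both $z$ and $z'$ lie in $\Delta M_0$.

In either case (8) holds. ∎

### 5.4 Two automatic groups

Let the basis of $A$ be the disjoint union of six *blocks*:

- the edge set of $X$, identified with that of $X'$;
- a copy of $\{x,y,q\}$;
- the four sets $\{a_5,a_5'\}$, $\{a_6\}$, $\{a_7\}$, $\{a_8\}$.

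Let the basis of $B$ consist of two blocks, each a copy of $\{x,y,q\}$. The three copies give embeddings $\iota_0:F\to A$ and $\iota_1,\iota_2:F\to B$.

Regard $\pi_1(X,o)$ as a free factor of $A$, and write $(\alpha,\beta):\pi_1(X,o)\to F\times F$ for the label map. Put $w=xyx^2yx^3y$. Define subgroups of $V=A\times B$:
$$\begin{aligned}
H_1&=\{(\pi,\iota_1\alpha(\pi)):\pi\in\pi_1X\},& H_2&=\{(\iota_0f,\iota_1f):f\in F\},\\
H_3&=\{(\iota_0f,\iota_2f):f\in F\},& H_4&=\{(\pi,\iota_2\beta(\pi)):\pi\in\pi_1X\},\\
H_5&=\langle(a_5,\iota_1x),(a_5',\iota_1y)\rangle,& H_6&=\langle(a_6,\iota_1x)\rangle,\\
H_7&=\langle(a_7,\iota_1y)\rangle,& H_8&=\langle(a_8,\iota_1w)\rangle .
\end{aligned}$$
Define $H_i'$ in the same way from $X'$ and its label map $(\alpha',\beta')$. Let $G$ and $G'$ be the corresponding groups from Theorem C, with $C_i=\mathbb Z^{i+1}$.

Each $H_i$ comes from a folded graph in which every edge has its own basis letter as first label. Such a graph is balanced: give the letters of $B$ weight $1$, and give each edge letter the length of the second label of its edge.

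Each track uses one block of $A$ and one block of $B$, and different tracks use different pairs of blocks. Let $\mu_i$ equal $1$ on the two blocks used by $T_i$, and $\frac12$ elsewhere. These weights separate the family. The same holds for the $H_i'$.

By Theorem C, $G$ and $G'$ are automatic. They are torsion-free because their vertex groups are. Their finite presentations are computable from the machine. An automatic structure can be computed from any finite presentation of an automatic group [ECH, Chapter 5]. So Theorem A follows from the next proposition.

**Proposition 5.4.** *The groups $G$ and $G'$ are isomorphic if and only if the machine accepts.*

*Proof.* Suppose the machine accepts. Take a path $\pi$ from $o$ to $o'$ in $X_0$ whose label $(u,v)$ satisfies $ug=gv$. Put $h=g^{-1}u^{-1}$, so that $hg=v^{-1}$. The loop $e\pi^{-1}$ in $X'$ has label $(qh,qhg)$.

Consider the automorphism of $V$ that sends $e\mapsto e\pi^{-1}$, sends $q\mapsto qh$ in all three copies of $F$, and fixes the other basis letters. It takes each $H_i$ onto $H_i'$. It therefore extends to an isomorphism $G\to G'$.

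Conversely, let $f:G\to G'$ be an isomorphism. We use the two Bass–Serre trees, whose edge stabilizers are free. Say that an edge has *type $i$* if it is a translate of the edge joining $V$ to $W_i$, or to $W_i'$.

*Step 1. Two distinct edges at a $V$-vertex have cyclic common stabilizer. It is trivial if their types differ.*

If $i\ne j$, then in at least one coordinate $H_i$ and $H_j$ project injectively into the free factors of different blocks. So their conjugates in $V$ meet trivially.

Now suppose that $H_i\cap vH_iv^{-1}\neq1$ with $v\in V\setminus H_i$. The first projection of $H_i$ is a free factor of $A$, hence malnormal. After multiplying $v$ by an element of $H_i$, we may therefore assume that $v=(1,b)$ with $b\ne1$. Injectivity of the first projection then shows that the second projection of the intersection centralizes $b$. So the intersection is cyclic. The same argument applies in $G'$.

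*Step 2. The subgroup $f(W_i)$ is conjugate to $W_i'$.*

A free abelian group of finite rank at least $3$ fixes a vertex. Otherwise it would translate along a line, and a copy of $\mathbb Z^2$ would fix an edge.

The group $C_i$ lies in such a subgroup and contains $\mathbb Z^2$. So $f(C_i)$ fixes exactly one vertex. The group $f(W_i)$ centralizes $f(C_i)$, so it fixes that vertex too. This is not a $V$-vertex, because $V$ contains no $\mathbb Z^3$.

Applying the same argument to $f^{-1}$ shows that $f(W_i)$ is the whole vertex group. The largest rank of an abelian subgroup of $W_i$ is $i+2$, which identifies the index $i$.

*Step 3. After composing $f$ with an inner automorphism, $f(V)=V$.*

If some $f(a)$ with $a\in A$ were hyperbolic, then $f([B,B])$ would fix its axis pointwise, contrary to Step 1. The same holds with $A$ and $B$ exchanged.

So $f(A)$ and $f(B)$ are finitely generated groups of elliptic elements, and each fixes a vertex. Since they commute, they fix a common vertex. No $W_i'$ contains a product of two nonabelian free groups, so this is a $V$-vertex. Applying the argument to $f^{-1}$ gives equality.

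*Step 4. The subgroup $f(H_i)$ is conjugate in $V$ to $H_i'$.*

The nontrivial group $f(H_i)=V\cap f(W_i)$ fixes the path from the vertex of $V$ to that of $f(W_i)$. By Step 1, all edges of this path have type $i$. So $f(H_i)$ lies in a $V$-conjugate of $H_i'$.

The same holds for $f^{-1}$. No $V$-conjugate of $H_i$ properly contains $H_i$, because the first projection is injective and has malnormal image. Hence the inclusion is an equality.

*Step 5. Constructing $\gamma$.*

The factors $A$ and $B$ are nonabelian free groups of different ranks. So $f|_V=f_A\times f_B$ for automorphisms $f_A$ of $A$ and $f_B$ of $B$.

Write $\phi\sim\psi$ if two homomorphisms differ by an inner automorphism of the target. If both images lie in a free factor, then retracting onto that factor shows that the conjugating element can be chosen in it.

Step 4 for $H_2$ gives $\gamma\in\operatorname{Aut}(F)$ with
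$$f_A\iota_0\sim\iota_0\gamma,\qquad f_B\iota_1\sim\iota_1\gamma.$$
For $H_3$ it gives a second automorphism of $F$. Comparing first coordinates shows that this automorphism is $\sim\gamma$. Hence $f_B\iota_2\sim\iota_2\gamma$.

For $H_1$, Step 4 gives an isomorphism $\eta:\pi_1X\to\pi_1X'$ with $f_A|_{\pi_1X}\sim\eta$ and $\gamma\alpha\sim\alpha'\eta$. For $H_4$ it gives a second such isomorphism, which is $\sim\eta$ by comparing first coordinates. Hence $\gamma\beta\sim\beta'\eta$.

It follows that $(\gamma\times\gamma)(M)$ is conjugate to $M'$ in $F\times F$.

*Step 6. Normalizing $\gamma$.*

By Step 4 for $H_5,\dots,H_8$, the automorphism $\gamma$ preserves the conjugacy classes of $F_0$, $\langle x\rangle$, $\langle y\rangle$ and $\langle w\rangle$. After composing with an inner automorphism, we may assume that $\gamma(F_0)=F_0$.

On the abelianization of $F_0$, the map $\gamma$ is diagonal with entries $\pm1$. The entries are equal, because $w$ has class $(6,3)$. By Nielsen's theorem that $\operatorname{Out}(F_0)\cong GL_2(\mathbb Z)$, the restriction $\gamma|_{F_0}$ is, up to conjugation, either the identity or the map inverting both $x$ and $y$.

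The second map sends $w$ to the inverse of its reversal. This is not conjugate to $w$, by abelianization. It is not conjugate to $w^{-1}$, because the cyclic sequences $(1,2,3)$ and $(3,2,1)$ differ.

So, after one more inner automorphism, $\gamma$ fixes $F_0$ pointwise. By Lemma 5.3, the machine accepts. ∎

This completes the proof of Theorem A.
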